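\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bfp}{\mathbf{p}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ER}{Erd\H{o}s--R\'{e}nyi }

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{hypothesis}{Hypothesis}

\title{Computational Converse Bounds for \ER Graph Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two correlated \ER graphs are observed after the vertex labels of one have been scrambled, and the task is to restore the labels.
Exhaustive search succeeds once the correlation passes a bound of Cullina and Kiyavash.
Efficient algorithms are known only at far higher correlation, and the evidence that this gap is real has so far come from the low-degree polynomial method.

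We give a polynomial-time average-case reduction to graph matching.
It starts from a planted constraint satisfaction problem, the large-alphabet analogue of noisy 4-XOR.
Suppose that this problem is hard a polynomial factor below its spectral threshold.
Then at every edge density $n^{-\gamma}$ with $0<\gamma<10/19$ there is a polynomially wide range of correlations in which exact recovery is possible, but no polynomial-time algorithm matches a constant fraction of the vertices or even distinguishes the graphs from an independent pair.
A second reduction, from planted dense subgraph under an exponential-time hypothesis, rules out running time $2^{O(n)}$ at any constant multiple of the recovery threshold when $\gamma<1/2$.
\end{abstract}

\section{Introduction}
\label{section:intro}
This paper is about the computational cost of graph matching, also called graph deanonymization.
Two graphs $G_a$ and $G_b$ share a set of $n$ vertices, and their edges are correlated.
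The labels of $G_a$ are permuted at random, and an observer of the two graphs tries to find the permutation.

For \ER graphs, Cullina and Kiyavash \cite{CK16} showed that very little correlation is needed if computation is free.
At edge density $n^{-\gamma}$ with $0<\gamma<1/2$, a correlation coefficient $\rho$ of order $\sqrt{\log n/n}$ is enough.
Their estimator searches through all $n!$ permutations.
Ten years later, the known polynomial-time algorithms still need $\rho$ bounded away from zero.
Can an efficient algorithm come close to the information-theoretic threshold?

A negative answer must rest on an assumption, since the search becomes easy if $\mathrm{P}=\mathrm{NP}$.
For sparse principal component analysis, community detection and many other problems, such answers have been given by reduction from a simpler planted problem.
To our knowledge, no such reduction was known for correlated \ER graphs anywhere above the information-theoretic threshold.

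Our main result is a reduction of this kind.
It turns a list of random clauses into two graphs.
Uniform clauses give independent graphs, and clauses with a planted assignment give correlated graphs with a uniformly random hidden permutation, both up to vanishing total variation distance.
The graphs can lie a polynomial factor above the threshold for exact recovery while the clauses lie a polynomial factor below their spectral threshold.
An efficient deanonymizer for these graphs would therefore break the spectral barrier for a planted constraint satisfaction problem.

The question matters for privacy.
Information-theoretic results say that a released network is safe only if it is nearly independent of the networks that an attacker holds.
A computational converse identifies cases in which the data determine every identity and an efficient attacker still cannot recover a constant fraction of them.

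Section~\ref{section:related} reviews earlier work.
Section~\ref{section:model} defines the graph model and the two source problems, and Section~\ref{section:results} states the results.
The main reduction is constructed in Section~\ref{section:reduction} and applied to recovery in Section~\ref{section:recovery}.
Section~\ref{section:pds} gives the second reduction.
Section~\ref{section:evidence} proves unconditional low-degree bounds for both source problems, and Section~\ref{section:conclusion} lists open questions.

\section{Related Work}
\label{section:related}
Pedarsani and Grossglauser \cite{PG11} introduced the model and found the first sufficient condition for exact recovery.
Cullina and Kiyavash \cite{CK16,CK17} improved the condition and proved a converse.
Wu, Xu and Yu \cite{WXY22} determined the sharp exact recovery threshold in a wide range of parameters, and Ding and Du \cite{DD23} did the same for partial recovery in sparse graphs.

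Barak et al.\ \cite{BCLSS19} gave quasi-polynomial matching algorithms at small constant correlation for certain densities.
In polynomial time, Mao, Wu, Xu and Yu \cite{MWXY23} and Ganassali, Massouli\'e and Semerjian \cite{GMS24} reach every constant $\rho^2$ above Otter's constant $0.338\ldots$ when the average degree is large enough.
Ding and Li \cite{DL23} reach every constant $\rho>0$ when the average degree is polynomial.

The closest results to ours are low-degree lower bounds.
Ding, Du and Li \cite{DDL25} proved that polynomials of degree $O(1/\rho)$ cannot strongly separate correlated from independent graphs.
They proved a similar statement below Otter's constant for subpolynomial average degree, and Li \cite{Li25} derived hardness of partial recovery in that regime from the low-degree conjecture.
These results cover a larger set of parameters than ours.
They apply to general algorithms only through that conjecture, whose general formulations have counterexamples \cite{BHJK25,Mao26}.
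A reduction applies to every algorithm and needs an assumption about just one problem.

Reductions between planted problems were developed by Berthet and Rigollet \cite{BR13}, by Hajek, Wu and Xu \cite{HWX15}, and by Brennan, Bresler and Huleihel \cite{BBH18}, among others.
Bresler and Harbuzova \cite{BH26} recently gave reductions between noisy XOR and tensor problems.
The hidden object in these works is a subset or a vector, and not a bijection between two observed structures.
From this literature we borrow the device of constructing an exact signed kernel and then discarding its small negative part \cite{HWX15,LBP24}.

Our first source problem follows the planted model of Feldman, Perkins and Vempala \cite{FPV15}.
They considered Boolean clauses on $V$ variables whose planting distribution is $(k-1)$-wise uniform, and proved that efficient statistical query algorithms need about $V^{k/2}$ clauses.
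Related sum-of-squares lower bounds are due to Kothari, Mori, O'Donnell and Witmer \cite{KMOW17}.
Our second source problem is recovery of a planted dense subgraph, for which low-degree bounds were proved by Schramm and Wein \cite{SW22} and by Sohn and Wein \cite{SW25}.

\section{Model}
\label{section:model}
\subsection{Notation}
We write $[n]=\{1,\dots,n\}$ and identify a graph with the indicator function of its edges.
A permutation $\pi$ acts on vertex pairs through $l(\pi):\{i,j\}\mapsto\{\pi(i),\pi(j)\}$.
The identity matrix is $I$, and $J$ is the $n\times n$ matrix with all entries $1/n$.
Tensor products are indexed by $(P\otimes Q)_{(i,j),(i',j')}=P_{ii'}Q_{jj'}$.
The operator and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$.
For signed measures on a countable set, $\mu\approx\mu'$ means $\|\mu-\mu'\|_1=o(1)$.

Algorithms may be randomized and are given the parameters of the model.
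We ignore the exponentially small errors caused by sampling with finite precision.

\subsection{The Deanonymization Problem}
Let $\bfp=(p_{11},p_{10},p_{01},p_{00})$, which may depend on $n$.
Under $ER(n,\bfp)$ the pairs $(G_a(e),G_b(e))$ are independent over vertex pairs $e$, and each takes the value $(j,k)$ with probability $p_{jk}$.
A star denotes summation over an index, so the two edge densities are $p_{1*}$ and $p_{*1}$.

The observation is $(G_a\circ l(\Pi),G_b)$, where $\Pi$ is an independent uniform permutation.
Call its law $\mathcal P$.
Let $\mathcal Q$ be the law of two independent \ER graphs with the same densities.
A test achieves \emph{detection} if its acceptance probabilities under $\mathcal P$ and $\mathcal Q$ differ by at least a positive constant for all large $n$.
A deanonymizer achieves \emph{partial recovery} if, for some $\delta>0$ and all large $n$, its output agrees with $\Pi$ on at least $\delta n$ vertices with probability at least $\delta$.

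Throughout, the covariance $\cov=p_{11}p_{00}-p_{10}p_{01}$ is positive. Put
\[
\rho=\frac{\cov}{\sqrt{p_{1*}p_{0*}p_{*1}p_{*0}}},
\qquad
q=\left(\sqrt{p_{11}p_{00}}-\sqrt{p_{10}p_{01}}\right)^2 .
\]
We have $q=\cov^2/(\sqrt{p_{11}p_{00}}+\sqrt{p_{10}p_{01}})^2$, $p_{11}=\cov+p_{1*}p_{*1}$ and $p_{00}=\cov+p_{0*}p_{*0}$. Hence
\begin{equation}
\label{eq:q}
\frac{\cov^2}{4(\cov+p_{1*}p_{*1})}\le q\le\min(\cov,\rho^2).
\end{equation}

\subsection{Planted Clauses}
Take $V$ variables with values in $\Z_w$, where $w\ge2$.
A \emph{literal} is a pair $(u,\xi)$ consisting of a variable and a value.
A \emph{clause} is an ordered list of four literals, with repetitions allowed.
For an assignment $s$, let
\[
\varphi_s(u,\xi)=\begin{cases}1&s_u=\xi,\\-1/(w-1)&s_u\ne\xi,\end{cases}
\]
and let $\varphi_s(C)$ be the product of $\varphi_s$ over the four literals of a clause $C$.

In the \emph{uniform} model we see $M$ independent uniform clauses.
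In the \emph{planted} model, $s$ is uniform and, given $s$, we see $M$ independent clauses with law
\[
P[C]=(Vw)^{-4}\bigl(1+\theta\varphi_s(C)\bigr).
\]
Any three literals of a planted clause are jointly uniform.
Apart from the choice of $\theta$, this is the only planting with that property in which $P[C]$ depends just on which literals are true.
For $w=2$ it is noisy 4-XOR.

The strength of the signal is
\[
\Lambda=M\theta^2/(w-1)^4,
\]
which is $M$ times the $\chi^2$-divergence of one clause from uniform, given $s$.
Arrange the centered clause counts in a $(Vw)^2\times(Vw)^2$ matrix and scale the entries to have unit variance under the uniform model.
The planted part has rank one and norm $\sqrt\Lambda$, while a typical row of the noise has length about $Vw$.
We therefore call $\Lambda\asymp(Vw)^2$ the \emph{spectral threshold}.

\begin{hypothesis}
\label{hyp:csp}
Fix $\epsilon>0$. Let $V\to\infty$ along any sequence, with $w\le V^{1/4}$, $0<\theta\le(w-1)/2$, $M=V^{O(1)}$ and $\Lambda\le(Vw)^{2-\epsilon}$.
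Then the acceptance probabilities of any polynomial-time test under the planted and uniform models differ by $o(1)$.
\end{hypothesis}

The bound on $\theta$ means that each clause is pure noise with probability at least one half.
For $w=2$ this is the usual hardness assumption for noisy 4-XOR.
We need it for a growing alphabet.
That extension is formulated here, and we do not know how to derive it from the Boolean case.

\subsection{Planted Dense Subgraph}
Let $S$ be a uniform $k$-subset of $N$ vertices.
Pairs inside $S$ are joined with probability $r_1$ and all other pairs with probability $r_0<r_1$, independently.

\begin{hypothesis}
\label{hyp:pds}
Fix $\beta\in(1/2,1)$ and $\epsilon>0$. Let $N\to\infty$ along any sequence, with $k=N^{\beta+o(1)}$, $r_0\le N^{-\epsilon}$, $r_1=O(r_0)$ and $k(r_1-r_0)^2/r_0=o(\log^2N)$.
Then no algorithm running in time $2^{O(k)}$ finds $S$ with probability bounded away from zero.
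\end{hypothesis}

Exhaustive search takes time $2^{\Theta(k\log k)}$, and it succeeds once $k(r_1-r_0)^2/r_0$ is a large multiple of $\log N$.
The problem is classical, but the running time in this hypothesis makes it much stronger than polynomial hardness.

\section{Results}
\label{section:results}
The main reduction is unconditional.

\begin{theorem}
\label{thm:reduction}
Fix $\epsilon>0$. Let $n=V^2w\to\infty$ with $w$ dividing $V$. Suppose that
\begin{equation}
\label{eq:conditions}
q\ge 1/n,\qquad (n\rho^2)^2\le w\,n^{-\epsilon},\qquad w^5\max(p_{1*},p_{*1})\le n^{-\epsilon}.
\end{equation}
Then $w\le V^{1/4}$ for large $n$, and there are $M\le n^2$ and $\theta=o(w)$, with $\Lambda=\Theta(n^2\rho^2)$, for which the following holds.
There is a polynomial-time map from lists of $M$ clauses to pairs of graphs that sends the planted model to $\mathcal P$ and the uniform model to $\mathcal Q$, each up to total variation distance $o(1)$.
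\end{theorem}

It gives the following converse.

\begin{theorem}
\label{thm:main}
Assume Hypothesis~\ref{hyp:csp} and fix $\gamma,\eta>0$.
If $p_{1*},p_{*1}\le n^{-\gamma}$, $q\ge1/n$ and
\[
n\rho^2\le n^{\gamma/10-\eta},
\]
then no polynomial-time algorithm achieves detection or partial recovery.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, detection part]
By \eqref{eq:q} we have $n\rho^2\ge1$ and $\cov\ge1/n$, so $\eta\le\gamma/10$ and $\gamma\le1$.
Choose powers of two $V\ge w$ with $n=V^2w\to\infty$ and $w=n^{\gamma/5-\eta+o(1)}$.
Then \eqref{eq:conditions} holds with $\epsilon=\eta/2$.
Because $(Vw)^2=nw$,
\[
\Lambda/(Vw)^2=O(n\rho^2/w)=O(n^{-\epsilon}).
\]
A test achieving detection, composed with the map of Theorem~\ref{thm:reduction}, would contradict Hypothesis~\ref{hyp:csp}.
\end{proof}

Theorem~\ref{thm:main} should be compared with what is possible in unlimited time.

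\begin{theorem}[Cullina and Kiyavash \cite{CK16}]
\label{thm:ck}
If $q\ge2(\log n+\omega(1))/n$, then some deanonymizer finds $\Pi$ exactly with probability $1-o(1)$.
\end{theorem}

Let both densities equal $n^{-\gamma}$.
By \eqref{eq:q}, $nq$ has the order of $\min(n\rho^2,n^{1-\gamma}\rho)$.
At $n\rho^2=n^{\gamma/10}$ this minimum is a positive power of $n$ whenever $0<\gamma<10/19$.
For each such $\gamma$, Theorems~\ref{thm:main} and \ref{thm:ck} therefore both apply over a polynomially wide range of $\rho$.

For example, take a parent graph of density $n^{-1/41}$ and subsample it twice, keeping each edge with probability $n^{-1/2+1/41}$.
The intersection graph has average degree $n^{1/41}$, where a little more than $2\log n$ would be enough for exact recovery.
Here $\gamma=1/2$ and $n\rho^2\sim n^{2/41}$, so Theorem~\ref{thm:main} applies.

Close to the threshold, the second hypothesis gives a much larger lower bound on the running time.

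\begin{theorem}
\label{thm:pds}
Assume Hypothesis~\ref{hyp:pds} and fix $\gamma\in(0,1/2)$.
If $p_{1*},p_{*1}\le n^{-\gamma}$, $p_{11}=O(p_{1*}p_{*1})$ and $\log n\le n\rho^2=o(\log^2n)$, then no algorithm running in time $2^{O(n)}$ achieves partial recovery.
\end{theorem}

When both densities equal $n^{-\gamma}$ we have $q\sim\rho^2/4$ in this range, so it includes every constant multiple of the bound in Theorem~\ref{thm:ck}.

\subsection{Generating Functions}
Both reductions first build directed multigraphs.
A \emph{slot} is an ordered pair in $[n]^2$, with loops allowed.
A \emph{configuration} $(A,B)$ assigns two nonnegative integers $A_e,B_e$ to each slot $e$; these are the numbers of arcs in the two multigraphs.
To \emph{flatten} a configuration, delete the loops and forget directions and multiplicities.

The generating function of a finite signed measure $\mu$ on configurations is
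\[
\sum_{A,B}\mu(A,B)\prod_e(1+x_e)^{A_e}\prod_f(1+y_f)^{B_f}.
\]
Convolution of measures multiplies generating functions, and $\|\mu*\mu'\|_1\le\|\mu\|_1\|\mu'\|_1$.
For probability measures, convolution is addition of independent configurations.

Define $a,b,h>0$ by
\[
p_{0*}=e^{-6a},\qquad p_{*0}=e^{-6b},\qquad p_{00}=e^{-6a-6b+2h},
\]
and put $\varrho=h/\sqrt{ab}$ and $t=n\varrho^2$.
When the densities tend to zero,
\begin{equation}
\label{eq:asymp}
a\sim p_{1*}/6,\qquad b\sim p_{*1}/6,\qquad h\sim\cov/2,\qquad t\sim9n\rho^2 .
\end{equation}
For a real matrix $T$ indexed by slots, let $\nu_j(T)$ be the signed measure with generating function
\[
\exp\Bigl(ja\sum_ex_e+jb\sum_fy_f+h\,x^{\top}Ty\Bigr).
\]
This function is entire, so $\nu_j(T)$ is finite. Its total mass is one, and
\begin{equation}
\label{eq:convolution}
\nu_j(T)*\nu_{j'}(T')=\nu_{j+j'}(T+T').
\end{equation}

\begin{lemma}
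\label{lemma:flatten}
If $h\le\min(a,b)$, then $\nu_2(I)$ and $\nu_3(I)$ are probability measures.
Flattening sends $\nu_3(I)$ to $ER(n,\bfp)$ and $\nu_3(0)$ to $\mathcal Q$.
\end{lemma}
\begin{proof}
We have $xy=((1+x)(1+y)-1)-x-y$.
So under $\nu_j(I)$ the slots are independent and $(A_e,B_e)=(Z_a+Z,Z_b+Z)$, where $Z_a,Z_b,Z$ are independent Poisson variables with means $ja-h$, $jb-h$ and $h$.
A vertex pair has two slots.
For $j=3$ it is empty in the first graph, in the second, and in both with probabilities $e^{-6a}$, $e^{-6b}$ and $e^{-6a-6b+2h}$.
The claim about $\nu_3(0)$ is the same computation with $h=0$.
\end{proof}

\section{Proof of the Reduction}
\label{section:reduction}
Partition the vertices into \emph{blocks} of size $\ell$.
A \emph{cell} is an ordered pair $(i,i')$ of vertices in the same block, thought of as the guess that $i$ is matched to $i'$.
An \emph{atom} is an ordered pair of cells $(i,i'),(j,j')$.
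We also write it as the pair of slots $e=(i,j)$, $f=(i',j')$.

The plan is to encode the assignment as a permutation that preserves the blocks, to read each clause as an atom $(e,f)$, and to add the arc $e$ to $A$ and the arc $f$ to $B$.
Three things then need attention.
First, most atoms are wrong guesses, and they also correlate the graphs. Section~\ref{subsection:cancel} cancels their effect.
Second, because the planting is 3-wise uniform, matched vertices get uncorrelated degrees. Section~\ref{subsection:degrees} supplies the missing correlation.
Third, the resulting pattern of correlations is only close to a permutation matrix. Section~\ref{subsection:hiding} shows that the difference is invisible after a random relabeling.
Section~\ref{subsection:assembly} gives the encoding and combines these steps.

\subsection{Cancelling the wrong guesses}
\label{subsection:cancel}
Given $\epsilon>0$, put $L=\lceil3/\epsilon\rceil$ and $\lambda=ab/L^2$.

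\begin{lemma}
\label{lemma:cancel}
Suppose that $\ell^2\max(a,b)\le n^{-\epsilon}$, and let $T$ be a matrix supported on atoms.
Suppose that we are given independent Poisson counts, one for each atom $(e,f)$, with means $\lambda+hT_{ef}\ge0$.
There is a polynomial-time map, not depending on $T$, whose output law is within $o(1)$ of the signed measure with generating function
\[
\exp\Bigl(a\sum_ex_e+b\sum_fy_f+h\sum_{e,f}T_{ef}(x_ey_f+x_e+y_f)\Bigr).
\]
If the rows and columns of $T$ sum to zero, this measure is $\nu_1(T)$.
\end{lemma}
\begin{proof}
For each occurrence of an atom $(e,f)$, add $e$ to $A$ and $f$ to $B$.
The result has generating function
\begin{equation}
\label{eq:project}
\exp\Bigl(\sum_{\text{atoms}}(\lambda+hT_{ef})(x_ey_f+x_e+y_f)\Bigr).
\end{equation}
Call the product of two blocks a \emph{tile}.
The atoms are exactly the pairs of slots that lie in a common tile.
Fix a tile, and let $X$ and $Y$ be the averages of $1+x_e$ and $1+y_f$ over its $\ell^2$ slots.
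Put $\alpha=a\ell^2$, $\beta=b\ell^2$ and $\kappa=\lambda\ell^4=\alpha\beta/L^2$.
The terms of \eqref{eq:project} in this tile that contain $\lambda$ give the factor $e^{\kappa(XY-1)}$.
It therefore suffices to add to each tile an independent configuration with generating function close to
\[
\exp\bigl(\alpha(X-1)+\beta(Y-1)-\kappa(XY-1)\bigr)=\sum_{j,k\ge0}g_{jk}X^jY^k .
\]
With $(j)_m$ denoting a falling factorial,
\[
g_{jk}=e^{\kappa-\alpha-\beta}\,\frac{\alpha^j\beta^k}{j!\,k!}\sum_{m\ge0}\frac{(-1)^m(j)_m(k)_m}{L^{2m}\,m!}.
\]
If $j,k\le L$, the terms of the alternating sum are nonincreasing in absolute value, so $g_{jk}\ge0$.
The other coefficients satisfy
\[
\sum_{\max(j,k)>L}|g_{jk}|\le e^{\kappa}\sum_{m>L}\frac{(\alpha+\beta+\kappa)^m}{m!}=O(n^{-3}),
\]
and all the coefficients together sum to one.
Sample $(j,k)\in\{0,\dots,L\}^2$ with probability proportional to $g_{jk}$.
Add $j$ independent uniform arcs of the tile to $A$ and $k$ to $B$.
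The error is $O(n^{-3})$ per tile.
There are at most $n^2$ tiles, so the total error is at most $(1+O(n^{-3}))^{n^2}-1=o(1)$.
\end{proof}

\subsection{Correlating the degrees}
\label{subsection:degrees}
\begin{lemma}
\label{lemma:degrees}
Let $\Xi$ be an $n\times n$ matrix, supported on cells, whose rows sum to zero.
Let $\lambda',\theta'>0$ satisfy $\lambda'\ell^2\le1$ and $\delta:=\varrho/(\lambda'\theta')\le n^{-\Omega(1)}$, and suppose that $na,nb\ge2\log n$.
Suppose that we are given independent Poisson counts, one for each cell, with means $\lambda'(1+\theta'\Xi_{ii'})\ge0$.
There is a polynomial-time map, not depending on $\Xi$, whose output law is within $o(1)$ of $\nu_1(\Xi\otimes J)$.
Reversing all arcs gives the same statement for $\nu_1(J\otimes\Xi)$.
\end{lemma}
\begin{proof}
Call each occurrence of a cell in the input a \emph{positive mark}.
Independently, give each cell a Poisson$(\lambda')$ number of \emph{negative marks}.
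Put
\[
X_i=\frac1n\sum_jx_{(i,j)},\qquad Y_{i'}=\frac1n\sum_{j'}y_{(i',j')},\qquad\kappa=\frac{nh}{\lambda'\theta'} .
\]
Thus $1+X_i$ is the generating function of one arc of $A$ from $i$ to a uniform vertex.
For a block $U$, let $\omega_U$ be the signed measure with generating function
\[
\exp\Bigl(\sum_{i\in U}(naX_i+nbY_i)\Bigr)\prod_{\text{marks }(i,i')\text{ in }U}(1\pm\kappa X_iY_{i'}),
\]
where each sign is the sign of the mark.
The numbers of marks are Poisson, so the expectation of the product is $\exp(nh\sum_{i,i'\in U}\Xi_{ii'}X_iY_{i'})$.
Hence the convolution of the measures $\E\omega_U$ over all blocks is $\nu_1(\Xi\otimes J)$.
It remains to sample approximately from $\omega_U$, given the marks.

Suppose that $U$ has $k$ marks, and let $m\ge\max(k,1)$.
Then $\omega_U$ is the convolution of a product Poisson law with $k$ signed measures, whose generating functions are
\[
\exp\bigl((naX_i+nbY_{i'})/m\bigr)\,(1\pm\kappa X_iY_{i'}).
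\]
Each of these adds $Z$ uniform arcs out of $i$ to $A$ and $Z'$ uniform arcs out of $i'$ to $B$, where $(Z,Z')$ has a signed law.
Since $Xe^{\alpha X}=\partial_\alpha e^{\alpha X}$, that law has density
\begin{equation}
\label{eq:tilt}
1\pm m\delta\,\widetilde Z\widetilde Z'
\end{equation}
with respect to independent Poisson variables with means $na/m$ and $nb/m$.
Here a tilde denotes standardization to mean zero and variance one.

If $k\le\lceil\log n\rceil$, take $m=\lceil\log n\rceil$.
The two Poisson means are at least one, so every fixed moment of $\widetilde Z\widetilde Z'$ is bounded.
Also $m\delta\le n^{-\Omega(1)}$.
Replace the second term of \eqref{eq:tilt} by zero where it exceeds one in absolute value, and normalize.
By a sufficiently high moment bound, this changes the measure by $O(n^{-3})$.
It leaves a probability law with bounded density, which we sample by rejection.

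If $k>\lceil\log n\rceil$, add nothing for this block.
Taking $m=k$ in \eqref{eq:tilt} shows that $\|\omega_U\|_1\le(1+k\delta)^k$.
The number $k$ is Poisson with mean $2\lambda'\ell^2\le2$.
So the expected error from this case is at most
\[
\sum_{k>\log n}\frac{2^k}{k!}\cdot2(1+k\delta)^k\le2\sum_{k>\log n}\Bigl(\frac{2e}{k}+2e\delta\Bigr)^k=O(n^{-3}).
\]
This bound also justifies taking the expectation of $\omega_U$ above.
The blocks are independent, there are at most $n$ of them, and each contributes error $O(n^{-2})$.
\end{proof}

\subsection{Hiding the blocks}
\label{subsection:hiding}
Let $\Phi$ be the $w\times w$ matrix with $1$ on the diagonal and $-1/(w-1)$ elsewhere.
A \emph{grid matrix} is an $n\times n$ matrix that, after a simultaneous permutation of its rows and columns, is block diagonal with blocks $\Phi\otimes\Phi$.
For any $n\times n$ matrix $\Xi$, put
\[
K(\Xi)=\Xi\otimes\Xi+\Xi\otimes J+J\otimes\Xi .
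\]

\begin{theorem}
\label{thm:hiding}
Let $\Xi$ be a uniformly random grid matrix.
If $h\le\min(a,b)$, $w\to\infty$ and $t^2/w\to0$, then $\E\,\nu_3(K(\Xi))\approx\nu_3(I)$.
\end{theorem}

The proof uses two lemmas.
The first is an instance of the classical correspondence between Poisson and Gaussian orthogonal expansions.

\begin{lemma}
\label{lemma:determinant}
If $\varrho\|T\|<1$, then $\nu_1(T)$ has a square-integrable density $g_T$ with respect to $\nu_1(0)$.
For two such matrices,
\[
\E_{\nu_1(0)}[g_Tg_{T'}]=\det(I-\varrho^2T^{\top}T')^{-1}.
\]
\end{lemma}
\begin{proof}
Let $\mathcal L_z$ be the density of Poisson$(a+z)$ with respect to Poisson$(a)$.
The signed measure with generating function $x^je^{ax}$ has density $c_j=\partial_z^j\mathcal L_z|_{z=0}$.
Since $\E[\mathcal L_z\mathcal L_{z'}]=e^{zz'/a}$, we have $\E[c_jc_k]=\one_{j=k}\,j!/a^j$.
This equals $\E[x^j\bar x^k]$ for a circular complex Gaussian $x$ of variance $1/a$.

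Let the $x_e$ and $y_f$ be independent circular complex Gaussians with variances $1/a$ and $1/b$.
Associate to a polynomial $F(x,y)$ the density of the measure with generating function $F\cdot\exp(a\sum x_e+b\sum y_f)$.
By the previous paragraph this map preserves inner products.
By taking limits of Taylor polynomials, it extends to entire functions that are square integrable for the Gaussian law.
Integrating first over $x$ and then over $y$ gives
\[
\E\exp\bigl(hx^{\top}Ty+h\bar x^{\top}T'\bar y\bigr)
=\E\exp\Bigl(\frac{h^2}{a}\,y^{\top}T^{\top}T'\bar y\Bigr)
=\det(I-\varrho^2T^{\top}T')^{-1}.
\]
The case $T'=T$, where the integrand is positive, gives the required square integrability.
\end{proof}

The second lemma uses a bounded size-bias coupling, in the manner of Ghosh and Goldstein \cite{GG11}.

\begin{lemma}
\label{lemma:concentration}
Let $P$ and $Q$ be symmetric $n\times n$ matrices with zero diagonal, row sums one, and entries in $[0,\delta]$.
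For a uniform permutation $\tau$, let $W=\sum_{i,j}P_{ij}Q_{\tau(i)\tau(j)}$.
Then $\E W=n/(n-1)$, and for $|z|\le1/(8\delta)$,
\[
\log\E e^{z(W-\E W)}\le16\delta z^2 .
\]
\end{lemma}
\begin{proof}
For $i\ne j$, the pair $(\tau(i),\tau(j))$ is uniform over ordered pairs of distinct points.
This gives the mean $\mu=n/(n-1)\le2$.
Independently of $\tau$ and of each other, choose $(i,j)$ with probability $P_{ij}/n$ and $(i',j')$ with probability $Q_{i'j'}/n$.
Compose $\tau$ with at most two transpositions, first to send $i$ to $i'$ and then to send $j$ to $j'$.
The result is uniform subject to these two constraints.
If $W^*$ is its value of $W$, then $\E[We^{zW}]=\mu\,\E e^{zW^*}$.

The permutation changed at no more than four points, so $|W^*-W|\le8\delta$.
Therefore
\[
\Bigl|\frac{d}{dz}\log\E e^{zW}-\mu\Bigr|\le\mu\bigl(e^{8\delta|z|}-1\bigr)\le32\delta|z| .
\]
Integrating gives the claim.
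\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
Put $\Delta=K(\Xi)-I$.
By \eqref{eq:convolution}, $\nu_3(K(\Xi))=\nu_1(\Delta)*\nu_2(I)$.
The second factor is a probability measure that does not depend on $\Xi$.
So it is enough to prove that $\E\,\nu_1(\Delta)\approx\nu_1(0)$.

The matrix $\Xi$ is symmetric, $\Xi J=0$, and its eigenvalues are $0$ and $(w/(w-1))^2$.
Hence the eigenvalues of $K(\Xi)$ lie in $[0,2]$ for large $w$, and $\|\Delta\|\le1$.
Also $\varrho^2=t/n\to0$.
Let $\Xi'$ be an independent copy of $\Xi$, with corresponding matrix $\Delta'$.
By Cauchy--Schwarz and Lemma~\ref{lemma:determinant},
\begin{equation}
\label{eq:second-moment}
\|\E\,\nu_1(\Delta)-\nu_1(0)\|_1^2\le\E\det(I-\varrho^2\Delta\Delta')^{-1}-1 .
\end{equation}

For any two grid matrices, define $\zeta$ by $\tr(\Xi\Xi')=n+1+\zeta$.
We have $\tr K(\Xi)=n^2+2n$ and $\tr(K(\Xi)K(\Xi'))=\tr(\Xi\Xi')^2+2\tr(\Xi\Xi')$.
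It follows that
\begin{equation}
\label{eq:trace}
\tr(\Delta\Delta')=3+2(n+2)\zeta+\zeta^2 .
\end{equation}
The two terms of $K$ containing $J$ are what keep a further term of order $n$ out of this identity.

Since $\zeta+1=\tr((\Xi-I)(\Xi'-I))$ and $\|\Xi-I\|_F^2=O(n/w)$, we always have $|\zeta|=O(n/w)$.
Applying \eqref{eq:trace} with $\Xi'=\Xi$ gives $\|\Delta\|_F^2=O(n^2/w)$.
For every $j\ge2$ we have $|\tr((\Delta\Delta')^j)|\le\|\Delta\|_F\|\Delta'\|_F$.
So for large $n$,
\begin{equation}
\label{eq:logdet}
-\log\det(I-\varrho^2\Delta\Delta')=\sum_{j\ge1}\frac{\varrho^{2j}}{j}\tr((\Delta\Delta')^j)\le3\varrho^2+4t|\zeta|+O(t^2/w).
\end{equation}

It remains to bound $\E e^{4t|\zeta|}$.
Write $\Phi=I-P$, so that $\Phi\otimes\Phi-I=-P\otimes I-I\otimes P+P\otimes P$.
This expresses $\Xi-I$ as a signed sum of three matrices that satisfy the conditions of Lemma~\ref{lemma:concentration} with $\delta=1/(w-1)$.
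Thus $\zeta+1$ is a signed sum of nine variables of the form $W$.
The signs add up to $(-1-1+1)^2=1$, so $\E\zeta=1/(n-1)$.
H\"older's inequality and Lemma~\ref{lemma:concentration}, with $z=\pm9\sqrt w$, give $\E e^{\sqrt w|\zeta|}=O(1)$.
By Jensen's inequality,
\[
\E e^{4t|\zeta|}\le\bigl(\E e^{\sqrt w|\zeta|}\bigr)^{4t/\sqrt w}=1+o(1).
\]
Together with \eqref{eq:logdet}, this shows that the right side of \eqref{eq:second-moment} tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
\label{subsection:assembly}
\paragraph{Parameters.}
By \eqref{eq:q}, \eqref{eq:conditions} and \eqref{eq:asymp}, for large $n$ we have
\begin{equation}
\label{eq:facts}
nh\ge\tfrac13,\qquad t\ge1,\qquad t^2=O(wn^{-\epsilon}),\qquad w^5\max(a,b)\le n^{-\epsilon},\qquad nab=\frac{(nh)^2}{t}\ge\frac1{9t}.
\end{equation}
In particular $w\to\infty$ and $t=o(w)$.
Next, $h/a=tb/(nh)\to0$ and $na\ge1/(9tb)\ge2\log n$, and the same holds with $a$ and $b$ exchanged.
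Also $w^{10}\le1/(ab)\le9nt\le nw=V^2w^2$, which gives $w\le V^{1/4}$.
Set
\[
\theta=h/\lambda,\qquad M_0=\lambda n^2w^4,\qquad M=4\lceil M_0\rceil .
\]
Then $\theta=L^2t/(nh)=o(w)$, $M_0\to\infty$, $M\le n^2$, and $\Lambda\sim4L^2nt=\Theta(n^2\rho^2)$.

\paragraph{The permutation.}
Index the variables by $\mathcal V=[V/w]\times\Z_w$.
For $v\in\mathcal V$ and $\xi\in\Z_w$, let $v+\xi$ denote addition in the second coordinate.
Take $\mathcal V\times\mathcal V\times\Z_w$ as the vertex set, with blocks $\{u\}\times(v+\Z_w)\times\Z_w$ of size $\ell=w^2$.
An assignment $s$ defines the map
\[
\pi_s(u,v,c)=(u,\;v+s_u,\;c+s_v).
\]
This is a permutation for every $s$, because $u$, $v$ and $c$ can be read off from the image in that order.

Every cell has the form $((u,v,c),(u,v+\xi,c+\eta))$.
So a cell is the same thing as an ordered pair of literals $(u,\xi),(v,\eta)$ together with an element $c\in\Z_w$.
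Let $\Xi^s$ be the matrix whose entry at this cell is $\varphi_s(u,\xi)\varphi_s(v,\eta)$, and which vanishes outside the cells.
If $i=(u,v,c)$ and $j=(u,v',c')$ lie in one block, then
\begin{equation}
\label{eq:grid}
\Xi^s_{i,\pi_s(j)}=\Phi_{v,v'}\,\Phi_{c+s_v,\,c'+s_{v'}},
\end{equation}
where the first factor is indexed by the second coordinates of $v$ and $v'$.
In the coordinates $(v,c+s_v)$, the right side is $\Phi\otimes\Phi$.
Thus $(\Xi^s_{i,\pi_s(j)})_{i,j}$ is a grid matrix.
In particular, the rows and columns of $\Xi^s$ sum to zero.

\paragraph{The map.}
Take three disjoint batches of clauses with independent Poisson$(M_0)$ sizes.
With probability $1-o(1)$, the $M$ clauses are enough for this.
Condition on $s$ in the planted model.
Within a batch, the counts of the clauses $C$ are independent and Poisson with means $\lambda w^2(1+\theta\varphi_s(C))$.

In the first batch, attach independent uniform elements of $\Z_w$ to the two halves of each clause.
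This turns the clause into an atom.
The atom counts are independent and Poisson with means $\lambda+h(\Xi^s\otimes\Xi^s)_{ef}$.
Apply Lemma~\ref{lemma:cancel} to them.

In each of the other two batches, keep only the clauses whose third and fourth literals are equal.
Attach a uniform element of $\Z_w$ to the first two literals to get a cell.
The average of $\varphi_s^2$ over the $Vw$ literals is $1/(w-1)$.
So the cell counts are independent and Poisson with means $\lambda Vw^2(1+\theta'\Xi^s_{ii'})$, where $\theta'=\theta/(w-1)$.
Thin them at random so that the factor $\lambda Vw^2$ becomes $\lambda'=\min(\lambda Vw^2,w^{-4})$.
Using $Vw=\sqrt{nw}$ and \eqref{eq:facts},
\[
\frac{\varrho}{\lambda'\theta'}\le\max\Bigl(\frac1{\sqrt{nabw}},\;w^5\sqrt{ab}\Bigr)=O(n^{-\epsilon/2}).
\]
Apply Lemma~\ref{lemma:degrees} to the second batch, and its reversed form to the third.

Add the three configurations.
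By \eqref{eq:convolution}, the law of the sum $(A,B)$ is within $o(1)$ of $\nu_3(K(\Xi^s))$, uniformly in $s$.
Rename the vertices of $A$ and of $B$ by independent uniform permutations $\tau_a$ and $\tau_b$, flatten, and output the two graphs.
No step uses $s$.

\paragraph{The output law.}
Put $\Pi=\tau_b\pi_s\tau_a^{-1}$.
This permutation is uniform and independent of $(\tau_a,A,B)$.
Pull the renamed $B$ back through $\Pi$.
By \eqref{eq:grid}, the resulting aligned configuration has law within $o(1)$ of $\E\,\nu_3(K(\Xi))$, where $\Xi$ is a fixed grid matrix conjugated by $\tau_a$ and hence is a uniform grid matrix.
By Theorem~\ref{thm:hiding} and Lemma~\ref{lemma:flatten}, the aligned graphs have law within $o(1)$ of $ER(n,\bfp)$.
They are independent of $\Pi$.
So the output, jointly with $\Pi$, is within $o(1)$ of the deanonymization model.

In the uniform model, the same steps apply with $\Xi^s$ replaced by $0$.
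The configuration has law within $o(1)$ of $\nu_3(0)$, so the output law is within $o(1)$ of $\mathcal Q$. \qed

\section{Proof of Hardness of Recovery}
\label{section:recovery}
For assignments $s$ and $s'$, put $R(s,s')=\frac1V\sum_u\varphi_s(u,s'_u)$.
Since $\Phi^2=\frac w{w-1}\Phi$, the average of $\varphi_s\varphi_{s'}$ over all literals is $R(s,s')/(w-1)$.
Hence a uniform clause $C$ satisfies
\begin{equation}
\label{eq:overlap}
\E\varphi_s(C)=0,\qquad\E[\varphi_s(C)\varphi_{s'}(C)]=R(s,s')^4/(w-1)^4 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}, recovery part]
Suppose that a polynomial-time deanonymizer achieves partial recovery with constant $\delta$.
Choose $V$, $w$, $\theta$ and $M$ as in the detection part.
We build a test on $2M$ clauses, which is still within the range of Hypothesis~\ref{hyp:csp}.

Apply the reduction to the first $M$ clauses, run the deanonymizer, and undo $\tau_a$ and $\tau_b$.
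Call the result $\hat\pi$.
In the planted model, $\hat\pi$ agrees with $\pi_s$ on at least $\delta n$ vertices with probability at least $\delta-o(1)$.

For each of the $Vw$ pairs $(v,c)$, form a candidate assignment $\hat s$ as follows.
If the middle coordinate of $\hat\pi(u,v,c)$ is $v+\xi$ for some $\xi$, put $\hat s_u=\xi$, and otherwise put $\hat s_u=0$.
When the deanonymizer succeeds, averaging over $(v,c)$ shows that some candidate agrees with $s$ on at least $\delta V$ variables.
That candidate has $R(s,\hat s)\ge\delta-1/(w-1)\ge\delta/2$.

Score each candidate by the sum of $\theta\varphi_{\hat s}(C)$ over the other $M$ clauses.
Condition on $s$ and on the candidates.
By \eqref{eq:overlap}, a score has mean $\Lambda R(s,\hat s)^4$ in the planted model and mean zero in the uniform model.
In both models its variance is at most $(1+\theta)\Lambda\le w\Lambda$.
Accept if some score exceeds $\frac12\Lambda(\delta/2)^4$.

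By Chebyshev's inequality and a union bound, the probability that some score deviates from its mean by that amount is $O(Vw^2/\Lambda)$.
This is $o(1)$ because $\Lambda=\Omega(n)=\Omega(V^2w)$.
So the test accepts with probability at least $\delta-o(1)$ in the planted model and $o(1)$ in the uniform model, contrary to the hypothesis.
\end{proof}

\section{Exponential Time}
\label{section:pds}
A planted subset has no built-in permutation.
In exponential time we can search for an arrangement of the vertices in which it forms one.

\begin{proof}[Proof of Theorem~\ref{thm:pds}]
Suppose that a deanonymizer runs in time $2^{O(n)}$ and achieves partial recovery with constant $\delta$.
Let $n$ and $\ell=n^{\gamma/3+o(1)}$ be powers of two, and put $N=n\ell$ and $k=n$.
Lemma~\ref{lemma:cancel} applies with $\epsilon=\gamma/4$.
Put $\theta=h/\lambda$.
The assumptions give $n^{-1/2}\le\theta=O(1)$, and hence also $h=o(\min(a,b))$.
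For large integer constants $D$ and $m$, let
\[
r_0=(2+D)\lambda,\qquad\psi=(1+\theta)^m-1,\qquad r_1=(1+\psi)r_0 .
\]
Then $k(r_1-r_0)^2/r_0=O(n\lambda\theta^2)=O(n\rho^2)$, so Hypothesis~\ref{hyp:pds} applies.
We show how to find $S$ in time $2^{O(n)}$.

\emph{Poisson counts.}
Let $P_0$ and $P_1$ be the Poisson laws with means $r_0$ and $(1+\theta)r_0$.
In the manner of \cite{HWX15}, put
\[
Q_0=P_0-\frac{P_1-P_0}{\psi},\qquad Q_1=P_0+\frac{(1-r_0)(P_1-P_0)}{r_0\psi}.
\]
Then $(1-r_i)Q_0+r_iQ_1=P_i$ for $i=0,1$.
We have $P_1(j)/P_0(j)=e^{-r_0\theta}(1+\theta)^j$ and $\psi\ge\theta$.
It follows that for large $n$, $Q_1$ is nonnegative and $Q_0(j)\ge0$ for $j\le m$.
The negative mass of $Q_0$ is at most $((1+\theta)r_0)^{m+1}/\theta$, which is $o(N^{-2})$ for large $m$.
Discard it and normalize.

Replace each edge by a sample from $Q_1$ and each non-edge by a sample from $Q_0$.
Then split each count into two parts by random thinning.
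Up to total variation $o(1)$, this gives two Poisson multigraphs that are independent given $S$.
Their means are $2\lambda$ and $D\lambda$ per pair, multiplied by $1+\theta$ inside $S$.

\emph{Finding part of $S$.}
Choose a uniform bijection between the $N$ vertices and the $n\ell$ cells.
The probability that $S$ becomes $\{(i,\pi(i)):i\in[n]\}$ for some permutation $\pi$ is
\[
(\ell!)^{n/\ell}\Big/\binom{n\ell}{n}\ge\frac{(\ell/e)^n}{(e\ell)^n}=e^{-2n}.
\]
Try $\lceil ne^{2n}\rceil$ independent bijections, and perform the following steps for each.
With probability $1-o(1)$ one of them has this property, and we analyze the first that does.

Orient each edge of the first multigraph at random, so that it becomes an atom.
Give each atom consisting of two equal cells an independent Poisson$(\lambda)$ count.
The atom counts now have means $\lambda+hT_{ef}$, where $T_{ef}=1$ if $e$ is not a loop and $f$ is its image under $\pi$, and $T_{ef}=0$ otherwise.
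Apply Lemma~\ref{lemma:cancel}.
In every slot, add independent Poisson$(2a-h)$ arcs to $A$ and Poisson$(2b-h)$ arcs to $B$, and then flatten.
As in Lemma~\ref{lemma:flatten}, the two graphs aligned by $\pi$ have law within $o(1)$ of $ER(n,\bfp)$.

Relabel one graph at random, run the deanonymizer, and undo the relabeling.
Its output names at most $n$ cells.
With probability at least $\delta-o(1)$, the set $S_0$ of named cells that lie in $S$ has size at least $\delta n$.
We try all subsets of the named cells, so one of our trials uses $S_0$.

\emph{Finding all of $S$.}
Given $S$, the set $S_0$ is independent of the second multigraph.
Put $\vartheta=\frac12D\lambda(\sqrt{1+\theta}-1)^2$.
Since $n\lambda\theta^2=\Omega(\log n)$, we can choose $D$ so that $\delta n\vartheta\ge3\log N$.
Decide whether each vertex outside $S_0$ belongs to $S$ by the likelihood ratio test on its counts to $S_0$ in the second multigraph.
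By the Bhattacharyya bound, each decision is wrong with probability at most $e^{-|S_0|\vartheta}\le N^{-3}$.
So with probability at least $\delta-o(1)$, the set $S$ is among the $2^{O(n)}$ sets produced by all the trials.

Among the sets of size $n$ produced, output the one that spans the most edges of the second multigraph.
An $n$-set with $j\ge1$ vertices outside $S$ trades at least $j(n-1)/2$ pairs inside $S$ for the same number of other pairs.
By the same bound, it spans at least as many edges as $S$ with probability at most $e^{-j(n-1)\vartheta}$.
There are at most $N^{2j}$ such sets, and $\sum_{j\ge1}N^{2j}e^{-j(n-1)\vartheta}=o(1)$.
The output is therefore $S$ with probability at least $\delta-o(1)$, contrary to Hypothesis~\ref{hyp:pds}.
\end{proof}

\section{Evidence for the Hypotheses}
\label{section:evidence}
The bounds in this section are unconditional, and they are not used in the reductions.
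They check that each hypothesis agrees with the low-degree prediction for its problem.

Say that a function of $M$ clauses has degree $d$ if it is a sum of terms that each depend on at most $d$ clauses.
This is a form of the samplewise degree of Brennan et al.\ \cite{BBHLS21}.

\begin{proposition}
\label{prop:csp}
There is an absolute constant $c>0$ such that the following holds.
If $\Lambda\le(Vw)^2/D$ and $1\le D\le V/w$, then every $F$ of degree at most $cD$ satisfies
\[
(\E_{\mathrm{planted}}F-\E_{\mathrm{uniform}}F)^2\le O(1/D)\operatorname{Var}_{\mathrm{uniform}}F .
\]
\end{proposition}
\begin{proof}
Project the likelihood ratio $\E_s\prod_{i=1}^M(1+\theta\varphi_s(C_i))$ onto the mean-zero functions of degree at most $d=\lfloor cD\rfloor$.
By \eqref{eq:overlap}, the squared norm of the projection is
\[
\sum_{j=1}^d\binom Mj\frac{\theta^{2j}\,\E R^{4j}}{(w-1)^{4j}}\le\sum_{j=1}^d\frac{\Lambda^j\,\E R^{4j}}{j!},
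\]
where $R=R(s,s')$ for independent uniform $s$ and $s'$.
The variable $VR$ is a sum of $V$ independent centered terms, each bounded by one and with variance $1/(w-1)$.
The moment form of Bernstein's inequality gives $(\E|VR|^{4j})^{1/(4j)}=O(\sqrt{jV/w}+j)$.
Hence $\E R^{4j}\le(c_1j/(Vw))^{2j}$ for $j\le V/w$, with $c_1$ an absolute constant.
The sum is at most $\sum_{j=1}^d(ec_1^2j/D)^j$, which is $O(1/D)$ if $c$ is small.
Cauchy--Schwarz completes the proof.
\end{proof}

Throughout the range of Hypothesis~\ref{hyp:csp}, this excludes degree $V^{\Omega(1)}$.

For the dense subgraph we follow the convention of \cite{SW22,SW25}, in which the membership indicators $z_i$ are independent with mean $\varpi=k/N$.
Put $\mu=(r_1-r_0)/\sqrt{r_0(1-r_0)}$.
Sohn and Wein \cite{SW25} rule out degree $c/\mu^2$.
Far below the spectral threshold, their dual certificate method gives a further factor of $\log^2N$.

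\begin{proposition}
\label{prop:pds}
In the range of Hypothesis~\ref{hyp:pds}, let $d=\lfloor(1-\beta)^2\log^2N/(9\mu^2)\rfloor$, so that $d=\omega(k)$.
Every polynomial $F$ of degree at most $d$ in the edge indicators satisfies $\E[z_1F]\le(1+o(1))\varpi\sqrt{\E F^2}$.
That is, it does asymptotically no better than a constant.
\end{proposition}
\begin{proof}
Let $G$ be the observed graph.
For a graph $H$ with $v(H)$ vertices and $e(H)$ edges, put $\chi_H=\prod_{e\in H}(G(e)-r_0)/\sqrt{r_0(1-r_0)}$.
Summing over the connected graphs $H$ that contain vertex $1$ and have at most $d$ edges, let
\[
U=\sum_H\mu^{e(H)}\Bigl(\frac{\varpi}{1-\varpi}\Bigr)^{v(H)}\chi_H\,\one\{z=0\text{ on the vertices of }H\}.
\]
Let $H'$ be any graph with at most $d$ edges.
When the indicator equals one, all pairs that touch $H$ have edge probability $r_0$.
So the only term contributing to $\E[U\chi_{H'}]$ is the one in which $H$ is the component of vertex $1$ in $H'$.
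Its contribution is $\mu^{e(H)}\varpi^{v(H)}\E\chi_{H'\setminus H}=\E[z_1\chi_{H'}]$.
Thus $\E[z_1F]=\E[UF]\le\sqrt{\E U^2\,\E F^2}$.

For the same reason the terms of $U$ are orthogonal, and $\E U^2=\sum_H\mu^{2e(H)}(\varpi^2/(1-\varpi))^{v(H)}$.
By Cayley's formula, at most $(eN)^{v-1}(v^2/2)^j/j!$ of the graphs $H$ have $v$ vertices and $v-1+j$ edges.
Since $(2j)!/(2^jj!)\le d^j$ for $j\le d$, we have $\sum_{j\le d}(\mu^2v^2/2)^j/j!\le e^{\mu v\sqrt d}$.
Treating $v=1$ separately and using $v\le2(v-1)$ otherwise,
\[
\E U^2\le\frac{\varpi^2}{1-\varpi}\sum_{v\ge1}\Bigl(\frac{eN\varpi^2\mu^2e^{2\mu\sqrt d}}{1-\varpi}\Bigr)^{v-1}.
\]
The ratio of this series is at most $N^{-(1-\beta)/3+o(1)}$.
\end{proof}

The usual heuristic associates degree $d$ with time about $e^d$, which agrees with Hypothesis~\ref{hyp:pds}.
That heuristic is not reliable to within logarithmic factors in the exponent, so the support here is weaker than for Hypothesis~\ref{hyp:csp}.

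\section{Conclusion}
\label{section:conclusion}
We reduced a planted constraint satisfaction problem to the matching of correlated \ER graphs.
Unless that problem can be solved a polynomial factor below its spectral threshold, the information-theoretic and computational thresholds for graph matching are polynomially far apart.
An independent assumption about planted dense subgraphs rules out even time $2^{O(n)}$ near the information-theoretic threshold.

The reductions do not reach the whole region that the low-degree bounds predict to be hard.
Lemma~\ref{lemma:cancel} needs most tiles to be empty, so the blocks can be large only when the graphs are sparse.
Constant density, correlation $n^{-o(1)}$, and the regime of subpolynomial degree below Otter's constant all remain open.

It would also be valuable to start from planted clique or from Boolean noisy XOR.
The alphabet plays an essential part in the present argument.
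The clauses lie below their spectral threshold only when $w$ exceeds $n\rho^2$, and $n\rho^2$ is at least of order $\log n$ wherever Theorem~\ref{thm:ck} applies.

\begin{thebibliography}{99}
\small
\bibitem{BCLSS19} B.~Barak, C.-N.~Chou, Z.~Lei, T.~Schramm, and Y.~Sheng. (Nearly) efficient algorithms for the graph matching problem on correlated random graphs. \emph{NeurIPS}, 2019.
\bibitem{BR13} Q.~Berthet and P.~Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.
\bibitem{BBHLS21} M.~Brennan, G.~Bresler, S.~B.~Hopkins, J.~Li, and T.~Schramm. Statistical query algorithms and low-degree tests are almost equivalent. \emph{COLT}, 2021.
\bibitem{BBH18} M.~Brennan, G.~Bresler, and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018.
\bibitem{BH26} G.~Bresler and A.~Harbuzova. Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016, 2026.
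\bibitem{BHJK25} R.-D.~Buhai, J.-T.~Hsieh, A.~Jain, and P.~K.~Kothari. The quasi-polynomial low-degree conjecture is false. \emph{FOCS}, 2025.
\bibitem{CK16} D.~Cullina and N.~Kiyavash. Improved achievability and converse bounds for \ER graph matching. \emph{SIGMETRICS}, 2016. arXiv:1602.01042.
\bibitem{CK17} D.~Cullina and N.~Kiyavash. Exact alignment recovery for correlated \ER graphs. arXiv:1711.06783, 2017.
\bibitem{DD23} J.~Ding and H.~Du. Matching recovery threshold for correlated random graphs. \emph{Ann. Statist.}, 51:1718--1743, 2023.
\bibitem{DDL25} J.~Ding, H.~Du, and Z.~Li. Low-degree hardness of detection for correlated \ER graphs. \emph{Ann. Statist.}, 53:1833--1856, 2025.
\bibitem{DL23} J.~Ding and Z.~Li. A polynomial-time iterative algorithm for random graph matching with non-vanishing correlation. arXiv:2306.00266, 2023.
\bibitem{FPV15} V.~Feldman, W.~Perkins, and S.~Vempala. On the complexity of random satisfiability problems with planted solutions. \emph{STOC}, 2015.
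\bibitem{GMS24} L.~Ganassali, L.~Massouli\'e, and G.~Semerjian. Statistical limits of correlation detection in trees. \emph{Ann. Appl. Probab.}, 34, 2024.
\bibitem{GG11} S.~Ghosh and L.~Goldstein. Concentration of measures via size-biased couplings. \emph{Probab. Theory Related Fields}, 149, 2011.
\bibitem{HWX15} B.~Hajek, Y.~Wu, and J.~Xu. Computational lower bounds for community detection on random graphs. \emph{COLT}, 2015.
\bibitem{KMOW17} P.~K.~Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. \emph{STOC}, 2017.
\bibitem{Li25} Z.~Li. Computational lower bounds for correlated random graphs via algorithmic contiguity. arXiv:2502.09832, 2025.
\bibitem{LBP24} M.~Lou, G.~Bresler, and A.~Pananjady. Computationally efficient reductions between some statistical models. Preprint, 2024.
\bibitem{MWXY23} C.~Mao, Y.~Wu, J.~Xu, and S.~H.~Yu. Random graph matching at Otter's threshold via counting chandeliers. \emph{STOC}, 2023.
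\bibitem{Mao26} S.~Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318, 2026.
\bibitem{PG11} P.~Pedarsani and M.~Grossglauser. On the privacy of anonymized networks. \emph{KDD}, 2011.
\bibitem{SW22} T.~Schramm and A.~S.~Wein. Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.}, 50, 2022.
\bibitem{SW25} Y.~Sohn and A.~S.~Wein. Sharp phase transitions in estimation with low-degree polynomials. arXiv:2502.14407, 2025.
\bibitem{WXY22} Y.~Wu, J.~Xu, and S.~H.~Yu. Settling the sharp reconstruction thresholds of random graph matching. \emph{IEEE Trans. Inform. Theory}, 68, 2022.
\end{thebibliography}

\end{document}
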